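\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bp}{\mathbf p}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
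\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)},ref={\rm\roman*},itemsep=3pt}

\title[The dynamical scaling limit of BLPP]{Noise sensitivity and the dynamical scaling limit\\ of Brownian last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brownian last-passage percolation is a semi-discrete inviscid stochastic Hamilton-Jacobi equation. We determine how its solutions respond when the forcing is perturbed by the Ornstein-Uhlenbeck dynamics. We prove that the model of size $n$, observed at dynamical times $\tau n^{-1/3}$, converges to a reversible Markov process of directed landscapes, whose Dirichlet form measures the overlap of geodesics. This process is ergodic. Consequently, passage times decorrelate exactly when the dynamical time is much larger than $n^{-1/3}$, as predicted by Ganguly and Hammond. In the limit, the covariance of passage times decays like $\tau^{-1+o(1)}$ and the overlap of geodesics like $\tau^{-2+o(1)}$. The eternal solutions of the model undergo the same transition.
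\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the stability of Brownian last-passage percolation (BLPP) under perturbations of its random environment. We first place the question among the stability problems for stochastic Hamilton-Jacobi equations and review what is known. Our contribution is described in Section \ref{sec:contribution}, and the model is defined in Section \ref{sec:setting}.

\subsection{Stochastic Hamilton-Jacobi equations}
An inviscid stochastic Hamilton-Jacobi equation is solved by optimizing a random action over paths. The optimal paths are its characteristics, or geodesics. A solution has two inputs, the initial condition and the forcing, and one can ask about stability with respect to either.

Stability with respect to the initial condition is the subject of the one force-one solution principle \cite{BK}. In BLPP, there is a distinguished eternal solution for each fixed velocity, given by a Busemann function \cite{ARS}, while at a random dense set of velocities there are two \cite{SS}. Rassoul-Agha and Sweeney \cite{RS} described the instability graph, on which these two solutions differ, and related it to their shocks.

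All of these objects belong to one fixed realization of the forcing. Here we ask how much the forcing can be changed before its solutions, geodesics, and instabilities are forgotten, and how this loss of memory takes place.

\subsection{KPZ scaling and the directed landscape}
BLPP belongs to the Kardar-Parisi-Zhang (KPZ) universality class. Over a distance $n$, its passage times fluctuate on the scale $n^{1/3}$ and its geodesics on the scale $n^{2/3}$. Dauvergne, Ortmann, and Vir\'ag \cite{DOV} proved that the rescaled passage times converge to the \emph{directed landscape}.

The landscape retains no trace of the white noise that drives the model. In fact, it is a black noise \cite{HP}. There is therefore no direct way to perturb it by adding a small amount of Gaussian noise. A dynamics on the landscape has to be obtained as a limit.

\subsection{Chaos and noise sensitivity}
Run the Ornstein-Uhlenbeck dynamics on the forcing for a time $u$. The weight of a fixed path of length $n$ changes by about $\sqrt{un}$. This matches $n^{1/3}$ when $u=n^{-1/3}$.

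Ganguly and Hammond \cite{GH}, building on Chatterjee's theory of superconcentration and chaos \cite{Cha}, proved that geodesics undergo a transition at this scale. The original and the perturbed geodesics share a vanishing fraction of their length when $u\gg n^{-1/3}$. They share a positive fraction when $u$ is below $n^{-1/3}$ by a sufficiently large subpolynomial factor. Ganguly and Hammond also showed that the passage time is stable for $u\ll n^{-1/3}$. They predicted that it decorrelates for $u\gg n^{-1/3}$ and left this open. The difficulty is that two geodesics can stop overlapping and still remain close enough to feel the same large-scale features of the forcing.

Related transitions for lattice models appear in \cite{ADS}, and the switching of geodesics under a dynamics is studied in \cite{Bha25}. Ahlberg, Hillairet, and Toropova \cite{AHT} proved that passage times in geometric last-passage percolation are noise sensitive. Their method extends that of Benjamini, Kalai, and Schramm \cite{BKS} and does not reach the scale $n^{-1/3}$.

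For critical planar percolation, the corresponding program was completed by Garban, Pete, and Schramm. They found the sharp threshold for noise sensitivity \cite{GPS10} and constructed the scaling limit of the dynamics \cite{GPS18}. To our knowledge, neither was previously available for a model in the KPZ class.

\subsection{Brownian LPP and our contribution}\label{sec:contribution}
We obtain both for BLPP. At dynamical times $u=\tau n^{-1/3}$, the model converges to a Markov process $(\cL^\tau)$ of directed landscapes. The process is ergodic, which shows that $n^{-1/3}$ is the exact threshold for noise sensitivity. We also identify the exponents with which covariances and overlaps decay in $\tau$.

The proofs have four steps.

First, we show that a geodesic is stable at the microscopic level below the threshold, with no subpolynomial loss. We perturb the levels at one distance scale at a time. Two competing paths are then exact geodesics of the same environment over a long stretch.

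Second, stability shows that the effect of the dynamics on a thin time slab is given, to first order, by the overlap of geodesics. Overlap is a function of the landscape. Exchanging slabs one at a time then shows that the scaling limit is unique. Such a Lindeberg exchange was used by Dauvergne and Zhang \cite{DZ} to characterize the static landscape.

Third, let $V(\tau)$ be the limiting covariance of the passage time. By Chatterjee's formula, the limiting overlap is $O=-V'$. We prove that $V\le\e+C_\e\tau O$ along a sequence $\tau\to\infty$. Since $O$ is monotone and integrable, this forces $V\to0$. Differential inequalities were used for noise sensitivity in percolation in \cite{TV}. Ours compares two geodesics that pass through the same block with two geodesics that overlap there. The error is controlled by the survival probability of planar Brownian motion in a wedge of angle $2\pi/3$, whose exponent is exactly the one needed.

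Fourth, a submultiplicative inequality turns qualitative decorrelation into the sharp exponents.

\medskip
{\bf Organization.} Section \ref{sec:setting} introduces the model, and Section \ref{sec:results} states the main results. Section \ref{sec:previous} lists the results that we take from the literature. Section \ref{sec:more} states four auxiliary lemmas, which are proved in Section \ref{sec:aux}. The four steps above occupy Sections \ref{sec:stab}--\ref{sec:exp}. Eternal solutions are treated in Section \ref{sec:bus}.

\medskip
{\bf Notation.} $C$ and $c$ are positive constants that may change from line to line. For random variables, $\langle F,G\rangle=\E[FG]$ and $\|F\|^2=\langle F,F\rangle$. $\Leb$ is Lebesgue measure. $\R^4_\uparrow$ is the set of $\bp=(x,r;y,t)$ with $r<t$.

\section{The setting}\label{sec:setting}

\subsection{Brownian LPP}
Let $\w$ be a white noise on $\Z\times\R$, that is, the derivative of a sequence $(B_k)_{k\in\Z}$ of independent two-sided standard Brownian motions. An up-right path $\pi$ from $(a,z)$ to $(b,z')$ is given by its exit points $z=X_{a-1}\le X_a\le\dots\le X_b=z'$. We identify $\pi$ with the union of the segments $\{k\}\times[X_{k-1},X_k]$. The length of a subset $A$ of $\Z\times\R$ is denoted by $|A|$. The weight of $\pi$ and the last-passage time are
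\[
\w(\pi)=\sum_{k=a}^b\bigl(B_k(X_k)-B_k(X_{k-1})\bigr)\quad\text{and}\quad
L_{(a,z),(b,z')}=\max_\pi\w(\pi).
\]
Maximizers are called geodesics. For fixed endpoints, the geodesic is almost surely unique.

\subsection{Scaling}
For real $n\ge1$ put
\[
\cL_n(x,r;y,t)=n^{-1/3}\Bigl(L_{(\lfloor rn\rfloor+1,\,rn+2xn^{2/3}),(\lfloor tn\rfloor,\,tn+2yn^{2/3})}-2(t-r)n-2(y-x)n^{2/3}\Bigr).
\]
In scaled coordinates, the point $(k,z)$ has \emph{time} $k/n$ and \emph{position} $(z-k)/(2n^{2/3})$. A time interval $I=(r,t]$ is called a \emph{slab}, and is identified with the levels $\lfloor rn\rfloor+1,\dots,\lfloor tn\rfloor$. Passage times across disjoint slabs are independent.

The limit of $\cL_n$ is the directed landscape $\cL$, a random continuous function on $\R^4_\uparrow$. For fixed $\bp$, it almost surely has a unique geodesic $\gamma_\bp$, which we view as a function of time.

A \emph{cylinder function} has the form $F=\phi(\cL(\bp_1),\dots,\cL(\bp_k))$, where $\phi\in C^2$ has bounded first and second derivatives. We use the same letter for the corresponding function of $\cL_n$. If $G=\psi(\cL(\bp_1),\dots,\cL(\bp_k))$ is another one, set
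\begin{equation}\label{form}
\cE_I(F,G)=\sum_{a,b}\E\bigl[\partial_a\phi\,\partial_b\psi\,\Leb\{t\in I:\gamma_{\bp_a}(t)=\gamma_{\bp_b}(t)\}\bigr],\qquad\cE=\cE_\R.
\end{equation}

\subsection{The dynamics}
Let $(\w^u)_{u\in\R}$ be the stationary Ornstein-Uhlenbeck process of white noises. Thus, for $u\ge0$, the pair $(\w^0,\w^u)$ has the law of $(\w,e^{-u}\w+\sqrt{1-e^{-2u}}\,\w')$, with $\w'$ an independent copy of $\w$. Write $\cL_n^\tau$ for $\cL_n$ computed in the environment $\w^{\tau n^{-1/3}}$. Let $\gamma_n^\tau$ be the geodesic of $\cL_n^\tau(0,0;0,1)$, and put
\[
V_n(\tau)=\Cov\bigl(\cL_n^0(0,0;0,1),\cL_n^\tau(0,0;0,1)\bigr)\quad\text{and}\quad
O_n(\tau)=n^{-1}\E|\gamma_n^0\cap\gamma_n^\tau|.
\]

\subsection{Eternal solutions and instability}
For fixed $\theta>0$, the Busemann function
\[
\mathcal B^\theta(a,z,b,z')=\lim_{k\to\infty}\bigl(L_{(a,z),(k,\theta k)}-L_{(b,z'),(k,\theta k)}\bigr)
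\]
exists almost surely \cite{ARS} and is an eternal solution. For $\xi\in\R$ let $\theta=1+2\xi n^{-1/3}$ and
\[
b_n^\xi(x)=n^{-1/3}\bigl(\mathcal B^\theta(1,2xn^{2/3},1,0)+2xn^{2/3}\bigr).
\]
For $\xi<\xi'$, the points of increase of $b_n^{\xi'}-b_n^\xi$ are the vertical edges, on level $1$, of the instability graph that \cite{RS} associates with this range of velocities. The Busemann function of the landscape is $b^\xi(x)=\lim_{T\to\infty}(\cL(x,0;\xi T,T)-\cL(0,0;\xi T,T))$; see \cite{BSS}. A second superscript $\tau$ indicates the dynamical time.

\section{An overview of the main results}\label{sec:results}

\subsection{The scaling limit}
Convergence of landscapes is always in distribution, with respect to uniform convergence on compact subsets of $\R^4_\uparrow$.

\begin{thm}\label{thm:limit}
There is a stationary reversible Markov process $(\cL^\tau)_{\tau\in\R}$, with each $\cL^\tau$ a directed landscape, such that the following hold.
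\begin{enumerate}
\item\label{limit.conv} For any $\tau_1,\dots,\tau_k$, the vector $(\cL_n^{\tau_1},\dots,\cL_n^{\tau_k})$ converges to $(\cL^{\tau_1},\dots,\cL^{\tau_k})$ as $n\to\infty$.
\item\label{limit.form} The transition semigroup $(U_\tau)$ is strongly continuous on $L^2$, and every cylinder function $F$ satisfies
\[\lim_{\tau\searrow0}\tau^{-1}\langle F,(1-U_\tau)F\rangle=\cE(F,F).\]
\item\label{limit.sym} The restrictions of the process to disjoint slabs are independent. Its law is invariant under the translations and shears of the directed landscape. For each $q>0$, it is also invariant under replacing $\cL^\tau(x,r;y,t)$ with $q\,\cL^{q\tau}(q^{-2}x,q^{-3}r;q^{-2}y,q^{-3}t)$.
\end{enumerate}
\end{thm}

We call this process the \emph{dynamical directed landscape}.

\subsection{The threshold}
The next theorem locates the transition exactly.

\begin{thm}\label{thm:threshold}
For each $F\in L^2$, $U_\tau F\to\E F$ as $\tau\to\infty$. Moreover, for any $\tau_n\ge0$ the following hold.
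\begin{enumerate}
\item If $\tau_n\to0$, then $(\cL_n^0,\cL_n^{\tau_n})$ converges to two identical directed landscapes and $O_n(\tau_n)\to1$.
\item If $\tau_n\to\tau\in(0,\infty)$, then the pair converges to $(\cL^0,\cL^\tau)$. These two landscapes are neither identical nor independent.
\item If $\tau_n\to\infty$, then the pair converges to two independent directed landscapes and $V_n(\tau_n)\to0$.
\end{enumerate}
\end{thm}

In unscaled terms, the correlation between the values of $L_{(1,0),(n,n)}$ in $\w^0$ and in $\w^{u_n}$ tends to zero if, and only if, $u_nn^{1/3}\to\infty$.

\begin{thm}\label{thm:exponents}
The limits $V(\tau)=\lim_nV_n(\tau)$ and $O(\tau)=\lim_nO_n(\tau)$ exist for $\tau>0$. There is a $c>0$, and for each $\e>0$ there is a $C$, such that for all $\tau\ge1$
\[
c\tau^{-1}\le V(\tau)\le C\tau^{-1+\e}\quad\text{and}\quad c\tau^{-2}\le O(\tau)\le C\tau^{-2+\e}.
\]
\end{thm}

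\subsection{Eternal solutions}
The Busemann process, and with it the increments that define the instability graph, follows the landscape.

\begin{cor}\label{cor:bus}
In the sense of finite-dimensional distributions in $(\xi,\tau,x)$, the process $b_n^{\xi,\tau}(x)$ converges, jointly with the landscapes, to the Busemann process $b^{\xi,\tau}(x)$ of $\cL^\tau$. The processes $b_n^{\cdot,0}$ and $b_n^{\cdot,\tau_n}$ are asymptotically equal if $\tau_n\to0$ and asymptotically independent if $\tau_n\to\infty$.
\end{cor}

\begin{rmk}
We treat only the Ornstein-Uhlenbeck dynamics. In Theorem \ref{thm:exponents} the limit in $n$ is taken first. We expect that $\e$ can be removed there, but we do not prove this.
\end{rmk}

\section{Inputs from previous works}\label{sec:previous}

\subsection{The directed landscape}
The first theorem comes from Theorem 1.5 and Section 13 of \cite{DOV} and Sections 8 and 13 of \cite{DV}. The moment bound follows from the identity with the largest GUE eigenvalue \cite{Bar} and the tail bounds of \cite{LR}.

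\begin{thm}\label{in:conv}
Along any sequence $n\to\infty$, there is a coupling in which the following hold almost surely. First, $\cL_n\to\cL$ uniformly on compact sets. Second, any sequence of geodesics whose scaled endpoints converge in $\R^4_\uparrow$ has a subsequence that converges uniformly to a geodesic of $\cL$. In addition, for fixed $\bp$, all moments of $\cL_n(\bp)$ are bounded as $n\to\infty$.
\end{thm}

We use the symmetries of $\cL$ from \cite{DOV}: translation, shear, $1{:}2{:}3$ scaling, and time reversal. We also use its independent increments, the composition law, and the quadrangle inequality. The last says that $\cL(x,r;y',t)-\cL(x,r;y,t)$ is nondecreasing in $x$ when $y\le y'$.

\begin{thm}\label{in:DL}
The directed landscape has the following properties.
\begin{enumerate}
\item\label{DL.shape} {\rm(\cite[Corollary 10.7]{DOV})} There is a random $\Xi\ge1$ with $\P(\Xi>m)\le Ce^{-cm^{3/2}}$ such that, for all $\bp=(x,r;y,t)$,
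\[
\Bigl|\cL(\bp)+\frac{(x-y)^2}{t-r}\Bigr|\le\Xi\,(t-r)^{1/3}\log^2\Bigl(2+|\bp|+\frac1{t-r}\Bigr).
\]
\item\label{DL.bubble} {\rm(\cite[Theorem 1]{Bha24}, \cite[Lemma 3.3]{Dau27})} Almost surely, the restriction of any geodesic to a closed interval in the interior of its lifetime is the unique geodesic between its endpoints.
\item\label{DL.RN} {\rm(\cite[Theorem 1.1]{Dau24})} On each compact interval, the increments of $\cL(0,0;\cdot,1)$ have a bounded density with respect to Brownian motion of diffusivity $2$.
\item\label{DL.SH} {\rm(\cite[Theorem 2.1]{BSS}; see \cite{DZ} for this form)} Let $W_\pm$ be independent two-sided Brownian motions of diffusivity $2$ and drifts $\pm\mu$, where $\mu>0$. Put $R_-=W_-$ and $R_+(x)=W_-(x)+\max_{y\le x}(W_+-W_-)(y)$. Then $R_+$ has the increments of a Brownian motion with drift $\mu$. If $\cL$ is independent of $W_\pm$, then the functions $z\mapsto\max_x\{R_\pm(x)+\cL(x,-1;z,0)\}$ have jointly the same increments in law as $R_\pm$.
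\end{enumerate}
\end{thm}

\subsection{Estimates for Brownian LPP}
Let $X_k$ be the exit points of the geodesic of $\cL_n(0,0;0,1)$.

\begin{thm}\label{in:BLPP}
There are constants $C,C_*,c$ such that the following hold for large $n$.
\begin{enumerate}
\item\label{B.mod} {\rm(\cite[Theorem 1.4 and Corollary 1.5]{GHnear})} For $1\le d\le n^{1/10}$, we have $\P(\max_k|X_k-k|>dn^{2/3})\le Ce^{-cd^3}$. For $n^{1/200}\le k\le n/2$, with probability at least $1-Ck/n$,
\begin{equation}\label{modulus}
|X_b-X_a-(b-a)|\le Ck^{2/3}\log(n/k)\quad\text{whenever }|b-a|\le k.
\end{equation}
\item\label{B.disj} {\rm(\cite[Theorem 1.1]{Ham})} Let $\delta\le c$ and $k\ge\delta^{-C_*}$. Take two intervals of length $4\delta k^{2/3}$, on levels $1$ and $k$, whose centers differ by $k+z$ with $|z|\le\delta^{-1/3}k^{2/3}$. The probability that they are joined by two disjoint geodesics is at most $\delta^{4/3}$.
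\item\label{B.RN} {\rm(\cite[Theorem 3.11]{CHH})} Let $d\ge1$ and $\exp(-n^{1/13})\le\e\le\exp(-Cd^6)$. Suppose an event about the increments of a function on $[-d,d]$ has probability at most $\e$ for Brownian motion of diffusivity $2$. Then it has probability at most $\e^{1/2}$ for $\cL_n(0,0;\cdot,1)$.
\end{enumerate}
\end{thm}

Parts \eqref{B.disj} and \eqref{B.RN} are weakened forms of the cited results, whose bounds are $\delta^{3/2-o(1)}$ and $\e\exp(Cd(\log\e^{-1})^{5/6})$. Other endpoints reduce to the ones above by translation and Brownian scaling.

\subsection{Gaussian calculus}
The facts in this subsection are standard; see \cite{Cha,Nua}. For $A\subset\Z\times\R$, let $E_A$ be the operator that integrates out the noise in $A$. Let $Z_A$ be $n^{-1/3}$ times the number operator of the noise in $A$. Thus $e^{-\tau Z_A}$ runs the dynamics in $A$ for time $u=\tau n^{-1/3}$. These operators are self-adjoint, nonnegative, and commute, and $Z_A$ is additive in $A$. We write $Z=Z_{\Z\times\R}$ and $P_\tau=e^{-\tau Z}$.

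The Malliavin derivative of a passage time is the indicator of its geodesic, so $\nabla\cL_n(\bp)=n^{-1/3}\one_\gamma$. If $\w'$ is obtained from $\w$ by running the dynamics in $A$ for time $u=\tau n^{-1/3}$, then
\begin{equation}\label{ibp}
\langle F,Z_Ae^{-\tau Z_A}G\rangle=n^{-1/3}e^{-u}\,\E\int_A\nabla F(\w)\,\nabla G(\w').
\end{equation}
In particular, $V_n'(\tau)=-e^{-\tau n^{-1/3}}O_n(\tau)$, and both $V_n$ and $O_n$ are completely monotone.

If $\int_A(\nabla F)^2\le\sigma^2$ almost surely, then Pisier's rotation argument \cite{Pis} gives
\begin{equation}\label{pisier}
\P\bigl(|F(\w)-F(\w')|>r\bigr)\le2\exp\bigl(-r^2/(4u\sigma^2)\bigr).
\end{equation}

\section{Further properties of geodesics}\label{sec:more}

We record four lemmas, whose proofs are given in Section \ref{sec:aux}. The first says that two disjoint geodesics cannot run side by side for long.

\begin{lem}\label{lm:slender}
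Fix $m\ge1$. Let $\delta$ be small, $k\ge\delta^{-C_*}$, $1\le R\le\delta^{-1/4}$, $N\ge1$, and $a_j=a_0+jk$. Consider the event that there are two disjoint geodesics across the levels $a_0+1,\dots,a_m$ whose exit points satisfy
\[
|X_{a_j}-X'_{a_j}|\le\delta k^{2/3}\quad(0\le j\le m),\qquad|X_{a_j}-X_{a_{j-1}}-k|\le Rk^{2/3}\quad(1\le j\le m),
\]
with $X_{a_0}$ in a given interval of length $Nk^{2/3}$. This event has probability at most $CN\delta^{-1}(R\delta^{1/3})^m$, where $C$ depends only on $m$.
\end{lem}

The second turns macroscopic closeness into microscopic overlap.

\begin{lem}\label{lm:close}
For all $d,h,\e>0$ there is a $\delta>0$ such that, for large $n$, the following holds with probability at least $1-\e$. Suppose two geodesics have positions in $[-d,d]$ and within $\delta$ of each other during a time interval $[r,t]\subset[-d,d]$. Suppose also that one of them is the unique geodesic between its endpoints. Then they coincide during $[r+h,t-h]$.

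Consequently, let $\gamma_n$ and $\gamma_n'$ be the geodesics of $\cL_n(\bp)$ and $\cL_n(\bp')$. In the coupling of Theorem \ref{in:conv}, for any slab $I$,
\begin{equation}\label{overlap}
n^{-1}|\gamma_n\cap\gamma_n'\cap I|\to\Leb\{t\in I:\gamma_\bp(t)=\gamma_{\bp'}(t)\}\quad\text{in probability.}
\end{equation}
\end{lem}

The third bounds the probability of a near tie. For a level $a$, let $M_a(z)$ be the largest weight of a path from $(1,0)$ to $(\lfloor n\rfloor,n)$ that exits level $a$ at $z$.

\begin{lem}\label{lm:twin}
Fix $h>0$. Let $hn\le a\le(1-h)n$, $d\ge1$, and $n^{-1}\le\e/\sqrt w\le\exp(-Cd^6)$. With probability at least $1-C(\e/\sqrt w)^{1/8}$, the following holds. In the window $|z-a|\le dn^{2/3}$, every point at which $M_a$ is within $\e$ of its maximum over the window is at distance less than $w$ from the maximizer.
\end{lem}

The last is a Brownian estimate, in which it is essential that the exponent is exact.

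\begin{lem}\label{lm:cone}
Let $W,W^1,W^2$ be independent Brownian motions of diffusivity $2$, started at $0$. For $q\in\{1,2\}$, $A\ge1$, and $T>0$,
\[
\P\bigl\{W(z)+W^a(z)\le A(1+z)^{1/4}\text{ for all }z\le T\text{ and }a\le q\bigr\}\le C(A^4/T)^{(q+1)/4}.
\]
\end{lem}

\section{Stability below the threshold}\label{sec:stab}

Let $\gamma$ be the geodesic of $\cL_n(0,0;0,1)$. For a set $A$ of levels, let $\gamma^A$ be this geodesic after the dynamics has been run in $A$ for time $u=\tau n^{-1/3}$.

\begin{prop}\label{pr:stab}
Fix $\tau,h>0$. There is a function $\beta(s)$, tending to $0$ as $s\to0$, such that the following holds. If $A=A(n)$ is a set of at most $sn+1$ consecutive levels in $[hn,(1-h)n]$, then
\[\varlimsup_{n\to\infty}n^{-1}\E|(\gamma\triangle\gamma^A)\cap A|\le s\beta(s).\]
\end{prop}

\begin{proof}
Put $k_0=\lceil n^{1/200}\rceil$ and $\alpha=\min(1/100,1/(200C_*))$. Fix an integer $m$ with $\alpha(m/4-1)\ge2$. For a scale $k\in[k_0,2sn]$ write
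\[\kappa=k/n,\qquad d=\log\log(1/\kappa),\qquad\e=k^{1/3}\kappa^{1/7}.\]
We may assume that $s$, and hence $\kappa$, is small.

\smallskip
\emph{Step 1. Displacement at one level.} Let $A'$ consist of at most $(2m+1)k$ consecutive levels. Let $X$ and $X'$ be the exit points of $\gamma$ and $\gamma^{A'}$. Let $\mathcal M$ be the event that both paths satisfy \eqref{modulus} at scale $k$ and stay in the window $|z-a|\le dn^{2/3}$ on every level $a$. By Theorem \ref{in:BLPP}\eqref{B.mod},
\begin{equation}\label{Mc}
\P(\mathcal M^c)\le Ce^{-cd^3}+C\kappa.
\end{equation}
Take a level $a\in[hn/2,(1-h/2)n]$ and a width $w\in[\kappa n^{2/3},k^{2/3}\vee1]$, or $w=\kappa^\alpha k^{2/3}$, or $w=n^{-1/200}$ if $k=k_0$. Assume that $\e/\sqrt w\le\kappa^{1/8}$. We claim that
\begin{equation}\label{onelevel}
\P(\mathcal M,\,|X_a-X'_a|>w)\le C(\e/\sqrt w)^{1/8}+C\kappa.
\end{equation}
In each case $w\ge\kappa n^{2/3}$, so the window can be covered by $Cd/\kappa$ intervals $J$ of length $w/2$. Consider the paths that have length at most $Ck$ in $A'$ and exit level $a$ inside the window. On $\mathcal M$ both geodesics are of this type. Let $D_J$ be the largest weight of such a path that exits in $J$, minus the largest weight of one that exits at distance at least $w/2$ from $J$.

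We have $\int_{A'}(\nabla D_J)^2\le Ck$ and $\e^2/(uk)=\kappa^{-1/21}/\tau$. By \eqref{pisier}, with probability at least $1-C\kappa$ the perturbation changes no $D_J$ by more than $\e$. Suppose this happens, $\mathcal M$ holds, and $|X_a-X_a'|>w$. For the interval $J$ that contains $X_a$, the variable $D_J$ is nonpositive after the perturbation. Hence $D_J\le\e$ before it. So $M_a$ comes within $\e$ of its maximum at distance at least $w/2$ from $X_a$. Lemma \ref{lm:twin} now gives \eqref{onelevel}.

\smallskip
\emph{Step 2. A distant perturbation.} Divide $A$ into groups of at most $k_0$ consecutive levels, and fix a group $Q$. Let $A'$ be the set of levels of $A$ that lie on one given side of $Q$, at distance in $(mk,2mk]$ from it. Between $Q$ and $A'$ there is a buffer of $mk$ unperturbed levels.

Suppose $\gamma$ and $\gamma^{A'}$ meet in the buffer. From the meeting point, going away from $A'$, they are geodesics of the same environment with the same endpoints. By the uniqueness of $\gamma$, they then agree on $Q$. Thus, if they differ on $Q$, they are disjoint geodesics of $\w$ across the buffer.

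Put $\delta=\kappa^\alpha$ and $w=\delta k^{2/3}$. Then $\e/\sqrt w\le\kappa^{1/8}$ and $k\ge\delta^{-C_*}$. Apply \eqref{onelevel} at the $m+1$ levels that cut the buffer into pieces of $k$ levels. If the displacement is at most $w$ at all of them and $\mathcal M$ holds, then the event of Lemma \ref{lm:slender} occurs, with $N=Cd\kappa^{-2/3}$ and $R=C\log(1/\kappa)$. By the choice of $m$, that event has probability at most $C\kappa$. Therefore
\begin{equation}\label{far}
\P(\gamma\text{ and }\gamma^{A'}\text{ differ on }Q)\le Ce^{-cd^3}+C\kappa^{1/64}.
\end{equation}

\smallskip
\emph{Step 3. The nearby perturbation.} Now let $A'$ be the set of levels of $A$ within distance $mk_0$ of $Q$. Take $k=k_0$ and $w=n^{-1/200}$. Then $\e/\sqrt w\le n^{-0.13}$, so $k_0(\e/\sqrt w)^{1/8}\to0$. Use \eqref{Mc} and a union bound in \eqref{onelevel}. With probability tending to one, all the endpoints of the segments in $Q$ move by at most $w$.

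\smallskip
\emph{Step 4. Conclusion.} The set $A$ is the disjoint union of the set in Step 3 and the sets in Step 2, for both sides and for $k=2^rk_0\le2sn$, $r\ge0$. Perturb these sets one after another. Each consecutive pair of environments has the law considered above, and the final geodesic has the law of $\gamma^A$, jointly with $\gamma$.

At $\kappa=2^{-j}$, the bound in \eqref{far} is at most $C\exp(-c\log^3j)$, which is summable in $j$. Hence there is a $\beta_1(s)\to0$ such that $|(\gamma\triangle\gamma^A)\cap Q|\le2k_0w$ outside an event of probability $\beta_1(s)+o(1)$.

Except on an event of probability $Ck_0/n$, both geodesics satisfy \eqref{modulus} at scale $k_0$, and so have length at most $Ck_0$ in every group. Their total length is always $n$. Summing over the groups completes the proof.
\end{proof}

In what follows, $s$ is a negative integer power of $2$, and sums over $I$ run over the slabs $(js,(j+1)s]$, $j\in\Z$.

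\begin{cor}\label{cor:stab}
Let $F$ be a cylinder function. Then for each $\tau>0$,
\begin{equation}\label{stab1}
\lim_{s\to0}\varlimsup_{n\to\infty}\sum_I\langle F,Z_I(1-e^{-\tau Z_I})F\rangle=0.
\end{equation}
Moreover,
\begin{equation}\label{stab2}
\lim_{\tau\to0}\varlimsup_{n\to\infty}\langle F,Z(1-e^{-\tau Z})F\rangle=0\quad\text{and}\quad
\lim_{\tau\to0}\varlimsup_{n\to\infty}n^{-1}\E|\gamma_n^0\triangle\gamma_n^\tau|=0.
\end{equation}
\end{cor}

\begin{proof}
Let $\gamma_a$ be the geodesics of the passage times on which $F$ depends. Let a prime indicate that the dynamics has been run in $I$. By \eqref{ibp}, the term of $I$ in \eqref{stab1} is at most $o(1)$ plus
\[
\frac Cn\sum_a\E|(\gamma_a\triangle\gamma_a')\cap I|+\frac Cn\sum_{a,b}\E\Bigl[|\gamma_a\cap I|\,\bigl(1\wedge|\cL_n(\bp_b)-\cL_n'(\bp_b)|^2\bigr)\Bigr].
\]
The ratio $n^{-1}|\gamma_a\cap I|$ is bounded, and converges in probability to a number that is at most $s$. Also, \eqref{ibp} gives $\E|\cL_n(\bp_b)-\cL_n'(\bp_b)|^2\le2\tau n^{-1}\E|\gamma_b\cap I|$. So the second sum is asymptotically at most $C\tau s^2$. For the first sum, use Proposition \ref{pr:stab} when $I$ is at distance at least $h$ from the endpoints of $\gamma_a$, and the bound $Cs$ otherwise. Summing over $I$ gives $C(\tau s+\beta(s)+h)$, which proves \eqref{stab1}.

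Only $m\le C/s$ slabs matter for $F$. By functional calculus, on such functions
\[Z(1-e^{-\tau Z})\le\sum_IZ_I\one\{Z_I>1\}+m\tau Z\le2\sum_IZ_I(1-e^{-Z_I})+m\tau Z.\]
Since $\langle F,ZF\rangle\le C$, the first limit in \eqref{stab2} follows from \eqref{stab1}. The second follows by taking $F=\cL_n(0,0;0,1)$ and using \eqref{ibp}.
\end{proof}

\section{The scaling limit}\label{sec:limit}

Fix $\tau>0$. The pairs $(\cL_n^0,\cL_n^\tau)$ are tight, by Theorem \ref{in:conv}. A subsequential limit is an exchangeable coupling of two landscapes, and so defines a self-adjoint Markov operator $U$ on $L^2(\cL)$. Since the limiting pair is independent on disjoint slabs, $U$ is a tensor product $\bigotimes_IU^I$. We show that $U$ does not depend on the subsequence.

\subsection{Discretization}
Let $F$ be a bounded cylinder function with dyadic times. Take $s$ so small that these times are multiples of $s$. Let $\Lambda\subset\R$ be a finite set that contains the positions of the endpoints in $F$. Define $F^\Lambda$ by replacing each passage time with the maximum over the paths whose positions at the multiples of $s$ lie in $\Lambda$. Then $F^\Lambda$ is a Lipschitz function of the vectors
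\[\zeta_I=\bigl(\cL(x,t;y,t+s)\bigr)_{x,y\in\Lambda},\qquad I=(t,t+s].\]

Two different sequences of positions almost surely give different weights. Indeed, in the first slab in which they differ, the difference of their weights has a density by Theorem \ref{in:DL}\eqref{DL.RN}, and it is independent of the later slabs.

Let $\mathcal C_I$ be the space of bounded Lipschitz functions of $\zeta_I$ that are $C^1$ on an open set of full probability. For almost every value of the other vectors, $F^\Lambda$ belongs to $\mathcal C_I$ as a function of $\zeta_I$. Formula \eqref{form} makes sense on $\mathcal C_I$ and for $F^\Lambda$. By \eqref{ibp}, \eqref{overlap}, and bounded convergence,
\begin{equation}\label{formconv}
\lim_{n\to\infty}\langle G,Z_IG'\rangle=\cE_I(G,G')
\end{equation}
for all these functions, and also for cylinder functions.

Write $\Lambda\to\R$ for a sequence of sets that increase to a dense set. Then $F^\Lambda\to F$ in $L^2(\cL)$, and the optimal discretized paths in $\cL$ converge uniformly to the unique geodesics. Theorem \ref{in:conv} and Lemma \ref{lm:close} show that the symmetric difference of the corresponding paths in BLPP has length $o(n)$ when $n\to\infty$ and then $\Lambda\to\R$. So \eqref{ibp} gives, for fixed $s$,
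\begin{equation}\label{disc}
\lim_{\Lambda\to\R}\varlimsup_{n\to\infty}\langle F-F^\Lambda,Z(F-F^\Lambda)\rangle=0.
\end{equation}

\subsection{Uniqueness}
For a product $U=\bigotimes_IU^I$ of self-adjoint Markov operators, define the remainder
\[\cR_I(G,G')=\tau\cE_I(G,G')-\langle G,(1-U^I)G'\rangle,\qquad\cR_I(G)=\cR_I(G,G).\]

\begin{defn}
A self-adjoint Markov operator $U$ that factorizes over slabs is \emph{$\tau$-admissible} if $\cR_I\ge0$ on each $\mathcal C_I$ and, for each $F$ as above,
\[\lim_{s\to0}\varlimsup_{\Lambda\to\R}\sum_I\cR_I(F^\Lambda)=0.\]
\end{defn}

\begin{lem}\label{lm:adm}
Every subsequential limit $U$ is $\tau$-admissible, and $U^2$ is $2\tau$-admissible.
\end{lem}

\begin{proof}
Put $r(x)=x-1+e^{-x}$. For $x\ge0$,
\[\tfrac12(1-e^{-x})^2\le r(x)\le x(1-e^{-x})\le x.\]
By \eqref{formconv}, $\cR_I(G)=\lim\langle G,r(\tau Z_I)G\rangle\ge0$, with the limit taken along the subsequence. Furthermore,
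\[
\sum_I\langle F^\Lambda,r(\tau Z_I)F^\Lambda\rangle\le2\tau\sum_I\langle F,Z_I(1-e^{-\tau Z_I})F\rangle+2\tau\langle F-F^\Lambda,Z(F-F^\Lambda)\rangle.
\]
The first claim follows from \eqref{stab1} and \eqref{disc}.

The remainder of $U^2$, with parameter $2\tau$, is $2\cR_I(G)+\|(1-U^I)G\|^2$. Testing against cylinder functions shows that
\[\|(1-U^I)G\|^2\le\varliminf\|(1-e^{-\tau Z_I})G\|^2\le2\cR_I(G).\]
So this remainder lies between $0$ and $4\cR_I(G)$.
\end{proof}

\begin{lem}\label{lm:unique}
There is at most one $\tau$-admissible operator.
\end{lem}

\begin{proof}
Let $U$ and $\wt U$ be admissible, with remainders $\cR$ and $\wt\cR$. Let $F$ and $G$ be bounded cylinder functions with dyadic times. Replace the factors of $U$ with those of $\wt U$ one at a time. This gives
\[\langle F^\Lambda,(U-\wt U)G^\Lambda\rangle=\sum_I\E\langle F_I,(U^I-\wt U^I)G_I\rangle.\]
Here $F_I,G_I\in\mathcal C_I$ are the random functions obtained by freezing the variables of the other slabs. The frozen variables of $F_I$ and $G_I$ are coupled by $U$ before $I$ and by $\wt U$ after $I$. Each of the two families has the law it has under the directed landscape.

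The form $\cE_I$ is the same for both operators, so $\langle F_I,(U^I-\wt U^I)G_I\rangle=\cR_I(F_I,G_I)-\wt\cR_I(F_I,G_I)$. By Fubini's theorem, $\E\cR_I(F_I)=\cR_I(F^\Lambda)$. The remainders are nonnegative forms, so the Cauchy-Schwarz inequality gives
\[
\Bigl|\sum_I\E\cR_I(F_I,G_I)\Bigr|^2\le\sum_I\cR_I(F^\Lambda)\cdot\sum_I\cR_I(G^\Lambda),
\]
and likewise for $\wt\cR$. Let $\Lambda\to\R$ and then $s\to0$. We obtain $\langle F,(U-\wt U)G\rangle=0$. Such functions are dense in $L^2(\cL)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By the two lemmas, $(\cL_n^0,\cL_n^\tau)$ converges, and the limiting operators satisfy $U_{2\tau}=U_\tau^2$. For cylinder functions $F$ and $G$, it follows that
\[
\|P_\tau F(\cL_n)-G(\cL_n)\|^2\to\langle F,U_{2\tau}F\rangle-2\langle U_\tau F,G\rangle+\|G\|^2=\|U_\tau F-G\|^2.
\]
So if $G$ approximates $U_\tau F$ in $L^2$, then $G(\cL_n)$ approximates $P_\tau F(\cL_n)$. Apply this repeatedly, together with the Markov property of $\w^u$. For $\tau_1<\dots<\tau_k$ and bounded cylinder functions $F_i$, we get
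\[
\E\prod_iF_i(\cL_n^{\tau_i})\to\E\bigl[F_1U_{\tau_2-\tau_1}\bigl(F_2U_{\tau_3-\tau_2}(\cdots F_k)\bigr)\bigr].
\]
This proves \eqref{limit.conv}, the semigroup property, and the Markov property.

By \eqref{formconv} and the bounds on $r$,
\[0\le\cE(F,F)-\tau^{-1}\langle F,(1-U_\tau)F\rangle\le\varlimsup_n\langle F,Z(1-e^{-\tau Z})F\rangle.\]
So \eqref{limit.form} follows from \eqref{stab2}.

For \eqref{limit.sym}, independence and translation invariance are inherited from BLPP. Dilating the horizontal axis by $1+2cn^{-1/3}$ commutes with the dynamics and becomes the shear $x\mapsto x+ct$ in the limit. Replacing $n$ with $nq^{-3}$ gives the scale invariance.
\end{proof}

\section{Decorrelation above the threshold}\label{sec:decor}

Write $\Phi=\cL_n(0,0;0,1)$. By Theorem \ref{thm:limit} and the moment bound, $V_n\to V$. The function $V$ is completely monotone. Derivatives of convex functions converge, so $O_n\to O=-V'$ on $(0,\infty)$. Since $O$ is nonincreasing and integrable,
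\begin{equation}\label{tauO}
\tau O(\tau)\to0\quad\text{as }\tau\to\infty.
\end{equation}
Our goal is to bound $V(\tau)$ by a multiple of $\tau O(\tau)$, up to a small error.

\subsection{Blocks}
Fix $R\ge1$ and a dyadic $h\in(0,1/4]$. For $s\le h$ put
\[\ell=s^{2/3}\quad\text{and}\quad\tau=\delta s^{-1/3},\]
with $\delta$ to be chosen below. A \emph{block} $B$ consists of the points of a slab $I=I(B)\subset(h,1-h]$ whose positions lie in $[x_B,x_B+\ell)$, where $x_B\in\ell\Z\cap[-R-1,R]$. Each slab contains at most $CR/\ell$ blocks.

Fix a block $B$. Obtain $\wt\w$ from $\w$ by running the dynamics for time $\tau n^{-1/3}$ on the levels up to the end of $I$, and resampling all later levels. Obtain $(\w^B,\wt\w^B)$ from $(\w,\wt\w)$ by replacing the pair, inside $B$, with an independent copy. Let $\wt\gamma$ be the geodesic of $\Phi(\wt\w)$, and let $x$ and $y$ be its positions at the two ends of $I=(t,t+s]$. Put
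\[Y_B=\bigl(\Phi(\wt\w)-\Phi(\wt\w^B)\bigr)_+.\]
Then $Y_B=0$ unless $\wt\gamma$ meets $B$, and
\begin{equation}\label{Ybound}
Y_B\le\bigl|\cL_n(x,t;y,t+s)(\wt\w)-\cL_n(x,t;y,t+s)(\wt\w^B)\bigr|.
\end{equation}

Take a large $K$ and a small $\theta$. Consider the geodesics of $\w$ across the middle third of $I$ whose endpoints lie in $x_B+\ell(\theta\Z\cap[-3K,3K])$. Let $T_B=T_B(\w)$ be the part of their union that lies within $2K\ell$ of $x_B$. For large $n$,
\begin{equation}\label{TB}
|T_B|\le Mns,\qquad\text{where }M=(6K/\theta+1)^2.
\end{equation}
Let $\cG_B$ be the event that, for \emph{all} $x,y$ within $K\ell$ of $x_B$:
\begin{enumerate}[label={\rm(\alph*)}]
\item the right side of \eqref{Ybound} is at most $Ks^{1/3}$;
\item every geodesic of $\wt\w$ from $(x,t)$ to $(y,t+s)$ shares length at least $ns/4$ with $T_B$.
\end{enumerate}
This event depends only on the noises in the slab $I$.

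\begin{lem}\label{lm:good}
Let $\e'>0$. For each sufficiently large $K$ there are $\theta,\delta>0$ such that $\varlimsup_n\P(\cG_B^c)\le\e'$ for all $s$ and $B$.
\end{lem}

\begin{proof}
Replace $n$ with $ns$ and translate. Then $s=\ell=1$, $x_B=0$, and $\tau=\delta$. By Theorems \ref{in:conv} and \ref{in:DL}\eqref{DL.shape}, for large $K$ it is very likely that (a) holds and that the geodesics in (b) stay in $[-2K,2K]$.

Work in the coupling of Theorem \ref{in:conv} for $\wt\w$, and fix $\eta>0$. Almost surely, for all small $\theta$ and large $n$, each geodesic in (b) stays within $\eta$ of a grid geodesic of $\wt\w$ throughout the middle third. Indeed, take the grid points nearest to its positions at times $1/3$ and $2/3$. If the claim failed, a subsequential limit would be a geodesic of $\cL$ whose middle third is not unique, contrary to Theorem \ref{in:DL}\eqref{DL.bubble}.

By Lemma \ref{lm:close}, we can therefore fix $\theta$ so that, with high probability, each geodesic in (b) shares length at least $0.3n$ with a grid geodesic of $\wt\w$. There are finitely many grid geodesics. By \eqref{stab2}, for small $\delta$ it is very likely that each of them differs from its counterpart in $\w$ by length at most $0.05n$. This gives (b).
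\end{proof}

Let $\cA_B$ be the event that $\cG_B$ holds and that the positions $x,y$ of $\wt\gamma$ are within $K\ell$ of $x_B$. Put
\[
\pi_B=\P\bigl(|\wt\gamma\cap T_B|\ge ns/4\,\big|\,\w\bigr)\quad\text{and}\quad
\widehat Y_B=(1+s^{-1/3}Y_B)\,\one\{\wt\gamma\text{ meets }B\}\,\one_{\cA_B^c}.
\]
On $\cA_B$ we have $|\wt\gamma\cap T_B|\ge ns/4$ and $Y_B\le Ks^{1/3}$. The typical configurations are controlled by the overlap, as follows.

\begin{lem}\label{lm:typical}
For large $n$, \ $s\sum_B\E\pi_B^2\le CKM\,O_n(2\tau)$.
\end{lem}

\begin{proof}
For a point $z$ of the slab $I$ let $\Gamma(z)=\P(z\in\wt\gamma\,|\,\w)$. This is a conditional expectation of $P_\tau\one_\gamma(z)$. Hence $\sum_I\E\int_I\Gamma^2\le\E|\gamma_n^0\cap\gamma_n^{2\tau}|=nO_n(2\tau)$.

On the other hand, $\int_{T_B}\Gamma\ge ns\pi_B/4$. By \eqref{TB} and the Cauchy-Schwarz inequality, $\int_{T_B}\Gamma^2\ge ns\pi_B^2/(16M)$. Each point belongs to at most $5K$ of the sets $T_B$.
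\end{proof}

\subsection{Atypical configurations}
Let $\mathcal F_B$ be generated by the four noises on the levels up to the end of $I(B)$.

\begin{lem}\label{lm:atypical}
Given $R$, $h$, and $\e_1>0$, one can choose $K,\theta,\delta$ so that, for all small $s$, all blocks $B$, and $q\in\{1,2\}$,
\[\varlimsup_{n\to\infty}\E\bigl(\E[\widehat Y_B\,|\,\mathcal F_B]^q\bigr)\le\e_1\ell^{(q+1)/2}.\]
\end{lem}

\begin{proof}
The left side is the expectation of a product $\prod_{a\le q}\widehat Y^a$ over $q$ replicas that share $\mathcal F_B$ and have independent noise after $I$.

\smallskip
\emph{Step 1. Passing to the limit.} Let $n\to\infty$ along a subsequence on which all the landscapes, the geodesics, and $\one_{\cG_B}$ converge jointly. The products are uniformly integrable, by the moment bound in Theorem \ref{in:conv}. Translate and rescale so that the block is $[0,1]\times[0,1]$, and put $N=1/\ell$. The limit consists of the following independent objects:
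\begin{itemize}
\item the passage times $f$ from the starting point to the bottom of the slab;
\item for each $a\le q$, the passage times $g^a$ from the top of the slab to the endpoint;
\item two coupled landscapes $\cL,\cL^B$ in the slab, and an event $\cG$ with $\P(\cG^c)\le\e'$.
\end{itemize}
By Theorem \ref{in:DL}\eqref{DL.RN}, the increments of $f$ and the $g^a$ on $[-N,N]$ have a density with respect to independent Brownian motions that is bounded by a constant $C(R,h)$. By Theorem \ref{in:DL}\eqref{DL.shape}, there is a variable $\Xi\ge1$, determined by the slab and with all moments bounded, such that both slab landscapes satisfy
\begin{equation}\label{slabshape}
\Bigl|\cL(x,r;y,t)+\frac{(x-y)^2}{t-r}\Bigr|\le\Xi\,(1+|x|+|y|)^{1/4}\qquad(0\le r<t\le1).
\end{equation}

\smallskip
\emph{Step 2. Deterministic consequences.} Consider one replica and drop the index $a$. Its geodesic crosses the slab from $x$ to $y$, where $(x,y)$ maximizes $f(x)+\cL(x,0;y,1)+g(y)$. Put $r=2+|x|+|y|$. By \eqref{Ybound} and \eqref{slabshape}, $\widehat Y\le C\Xi r$.

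Suppose the geodesic passes through a point $(z,t)$ of the block. Apply \eqref{slabshape} to it and to its two pieces. This gives $4(z-(1-t)x-ty)^2\le3\Xi r^{1/4}$, and hence $r\le C(\Xi+|x-y|)$. Next, comparison with the crossing from $z$ to $z$ gives, for every $z\in\R$,
\begin{equation}\label{compare}
f(z)+g(z)\le f(x)+g(y)-(x-y)^2+\Xi r^{1/4}+\Xi(1+2|z|)^{1/4}.
\end{equation}
At $z=x$ this yields $(x-y)^2\le g(y)-g(x)+3\Xi r^{1/4}$. Therefore
\begin{equation}\label{dichotomy}
r\le C\Xi\qquad\text{or}\qquad\osc_{[-r,r]}g\ge cr^2.
\end{equation}

Now suppose that the product of the $\widehat Y^a$ is nonzero. Let $\rho$ be the power of $2$ with $\rho/2<\max_ar^a\le\rho$. Let $\Omega_\rho$ be the sum of the oscillations of $f$ and the $g^a$ on $[-\rho,\rho]$. Three things follow.
\begin{enumerate}[label={\rm(\arabic*)}]
\item By \eqref{dichotomy}, the event $H_\rho=\{\Xi+\Omega_\rho/\rho\ge c\rho\}$ holds.
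\item Since $\cA_B$ fails, either $\cG$ fails or $\rho\ge K$.
\item By \eqref{compare}, for each $a\le q$, each sign, and all $z\ge0$,
\[(f+g^a)(\pm(\rho+z))-(f+g^a)(\pm\rho)\le C(\Omega_\rho+\Xi\rho)(1+z)^{1/4}.\]
\end{enumerate}

\smallskip
\emph{Step 3. The range $\rho\le N/2$.} Replace $f$ and the $g^a$ on $[-N,N]$ with Brownian motions, at the cost of a constant factor. Condition on the slab and on their increments in $[-\rho,\rho]$. The two signs in (3) are then independent. By Lemma \ref{lm:cone}, (3) has conditional probability at most $C(\Omega_\rho+\Xi\rho)^6N^{-(q+1)/2}$. So this range contributes at most
\[
CN^{-(q+1)/2}\sum_\rho\E\Bigl[(\Omega_\rho+\Xi\rho)^8\,\one_{H_\rho}\bigl(\one_{\cG^c}+\one\{\rho\ge K\}\bigr)\Bigr].
\]
For Brownian motions, $\P(H_\rho)$ decays faster than any power of $\rho$. By H\"older's inequality, the last sum is at most $C(\sqrt{\e'}+1/K)$.

\smallskip
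\emph{Step 4. The range $\rho>N/2$.} Apply Theorem \ref{in:DL}\eqref{DL.shape} to $g^a$ on the original scale, and call the constant $\Xi^a$. For $r\ge N/4$ it gives $\osc_{[-r,r]}g^a\le C\Xi^ar^2N^{-3/2}$. So \eqref{dichotomy} forces $\Xi\ge cN$ or $\max_a\Xi^a\ge cN^{3/2}$. The probability of this decays faster than any power of $N$. The moments of $\widehat Y^a$ grow at most polynomially in $N$. This range thus contributes $O(N^{-10})$.

To finish, choose $\e'$ small and $K$ large, and then $\theta$ and $\delta$ by Lemma \ref{lm:good}.
\end{proof}

\subsection{The differential inequality}

\begin{prop}\label{pr:ineq}
For each $\e>0$ there are $\delta$ and $C$ such that, for all small $s$ and $\tau=\delta s^{-1/3}$,
\[V(2\tau)\le\e+C\tau O(2\tau).\]
\end{prop}

\begin{proof}
Let $D$ be the union of the blocks. Choose $h$ small and $R$ large so that
\[\varlimsup_n\|(1-E_{D^c})\Phi\|^2\le\e/2\]
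for every $s$. This is possible by Theorem \ref{in:conv}. Indeed, $\Phi$ is close in $L^2$ to a truncation of the passage time from $(0,h)$ to $(0,1-h)$ over paths that stay in $[-R,R]$.

Write $E_{>I}$ for the operator that integrates out the levels after $I$. The following inequality between commuting projections holds:
\[1-\E\le(1-E_{D^c})+\sum_BE_{>I(B)}(1-E_B).\]
To see it, decompose $L^2$ according to the set of regions on which a function depends. A nonempty set either contains $D^c$, or consists of blocks and so has a block in its last slab. Apply the inequality to $P_\tau\Phi$. With $X_B=E_{>I(B)}P_\tau\Phi=\E[\Phi(\wt\w)\,|\,\w]$, we get
\[V_n(2\tau)=\Var(P_\tau\Phi)\le\|(1-E_{D^c})\Phi\|^2+\sum_B\|(1-E_B)X_B\|^2.\]

By symmetry, $\|(1-E_B)X_B\|^2=\E(X_B(\w)-X_B(\w^B))_+^2$. Moreover,
\[
\bigl(X_B(\w)-X_B(\w^B)\bigr)_+\le\E[Y_B\,|\,\w,\w^B]\le s^{1/3}\bigl(K\pi_B+\E[\widehat Y_B\,|\,\w,\w^B]\bigr).
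\]
The variable $\widehat Y_B$ does not involve the levels of $\w$ and $\w^B$ after $I$. So the last term is a conditional expectation of $\E[\widehat Y_B\,|\,\mathcal F_B]$. There are at most $CR/(s\ell)$ blocks. Lemmas \ref{lm:typical} and \ref{lm:atypical} now give
\[
V(2\tau)\le\frac\e2+CK^3M\,s^{-1/3}O(2\tau)+Cs^{2/3}\cdot\frac R{s\ell}\cdot\e_1\ell^{3/2}.
\]
The last term equals $CR\e_1$. Choose $\e_1$ so that it is at most $\e/2$.
\end{proof}

Together with \eqref{tauO} and monotonicity, this proves
\begin{equation}\label{Vzero}
\lim_{\tau\to\infty}V(\tau)=0.
\end{equation}
The same lemmas give the lower bounds.

\begin{lem}\label{lm:lower}
For $\tau\ge1$, we have $O(\tau)\ge c\tau^{-2}$ and $V(\tau)\ge c\tau^{-1}$.
\end{lem}

\begin{proof}
Take $h=1/4$, and $R$ so large that $\wt\gamma$ stays in $[-R,R]$ with probability at least $3/4$ for large $n$. We have $\P(\wt\gamma\text{ meets }B)\le\E\pi_B+\E\widehat Y_B$. Use Lemma \ref{lm:atypical} with $q=1$ and a small $\e_1$. For large $n$ it gives $\sum_{B\subset I}\E\pi_B\ge1/2$ in each slab $I\subset(1/4,3/4]$.

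By the Cauchy-Schwarz inequality, $\sum_{B\subset I}\E\pi_B^2\ge c\ell$. Lemma \ref{lm:typical} then gives $O(2\delta s^{-1/3})\ge cs^{2/3}$. Monotonicity extends the bound to all $\tau\ge1$, and integration gives the bound on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Let $F$ be a cylinder function. Then $|\nabla F|\le C\sum_a\nabla\cL_n(\bp_a)$ pointwise. Integrating \eqref{ibp} in the dynamical time gives
\[\Var(P_\tau F)\le C\sum_a\Var\bigl(P_\tau\cL_n(\bp_a)\bigr).\]
By \eqref{Vzero} and the symmetries in Theorem \ref{thm:limit}, the right side tends to zero as $n\to\infty$ and then $\tau\to\infty$. Hence $U_\tau F\to\E F$, and by density this holds for all $F\in L^2$. Since $\Var(P_\tau F)$ is nonincreasing in $\tau$, part (iii) follows.

We also have $\|P_\tau F-P_{\tau'}F\|^2\le C|\tau-\tau'|$. This gives the convergence in (i) and (ii). The overlap statement in (i) is \eqref{stab2}. Finally, by Lemma \ref{lm:lower} and monotonicity, $V>0$ and $V'<0$ on $(0,\infty)$. So $\cL^0$ and $\cL^\tau$ are neither independent nor identical.
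\end{proof}

\section{The decorrelation exponents}\label{sec:exp}

In this section we work with the dynamical directed landscape. For $T\ge1$ and $a,b\in\R$, let $\cN_T(a,b)$ be the event that there are $x\in[a,a+T^{2/3}]$, $y\in[b,b+T^{2/3}]$, and $z\in[0,1]$ with
\begin{equation}\label{nearopt}
\cL(x,-T;z,0)+\cL(z,0;y,T)\ge\cL(x,-T;y,T)-1.
\end{equation}
Put
\[Q_\tau(T)=\sup_{a,b}\P\bigl\{\cL^0\in\cN_T(a,b),\ \cL^\tau\in\cN_T(a,b)\bigr\}.\]
The operator $U_\tau$ is nonnegative and decreases in $\tau$. So $Q_\tau(T)$ decreases in $\tau$. By the Cauchy-Schwarz inequality, it also bounds the probability obtained by using different pairs $(a,b)$ in the two landscapes. By shear invariance, the supremum may be restricted to $a=b$.

We will use the following consequence of Theorem \ref{in:DL}\eqref{DL.shape}. Call $\cL$ \emph{$T$-regular} if $\Xi\le\log T$. This fails with probability smaller than any power of $T$. On this event, within distance $T^{10}$ of the origin and over durations $h\ge1$, passage times are within $Ch^{1/3}\log^3T$ of the parabola. Comparing a geodesic with its two pieces shows that it stays within $Ch^{2/3}\log^{3/2}T$ of its chord over any such duration. Iterate this over nested intervals of doubling length. If the chord of the whole geodesic has slope $v$, then its displacement over any time $h\ge1$ is at most
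\begin{equation}\label{displace}
|v|h+Ch^{2/3}\log^{3/2}T.
\end{equation}

We start with a single landscape.

\begin{lem}\label{lm:single}
For large $T$, \ $\sup_{a,b}\P(\cN_T(a,b))\le CT^{-2/3}\log^4T$.
\end{lem}

\begin{proof}
Take $a=b$ and rescale so that the times are $-1$, $0$, and $1$. With $\ell=T^{-2/3}$, the point $z$ lies in $[0,\ell]$, and the tolerance in \eqref{nearopt} becomes $\sqrt\ell$. Put $K=\log T$. We discard events whose probability is smaller than any power of $T$. By Theorem \ref{in:DL}\eqref{DL.shape}, we may assume that $|a|\le K$.

Take $R_\pm$ from Theorem \ref{in:DL}\eqref{DL.SH} with $\mu=10K$, and let $F_\pm(w)=\max_{x'}\{R_\pm(x')+\cL(x',-1;w,0)\}$. For $|w|\le1$, the maximizers are within $3K$ of $\pm5K$. So those of $F_-$ lie to the left of $x$ and those of $F_+$ to its right. By the quadrangle inequality, on $[-1,1]$ the increments of $\cL(x,-1;\cdot,0)$ lie between those of $F_-$ and those of $F_+$. Construct $G_\pm$ in the same way for the slab $(0,1]$, reversing time and using an independent copy of $R_\pm$. Put $S_\pm=F_\pm+G_\pm$. The oscillations of $S_\pm$ on $[0,\ell]$ are at most $K\sqrt\ell$.

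Now \eqref{nearopt} implies that
\[S_-(w)-S_-(0)\le3K\sqrt\ell\quad\text{and}\quad S_+(-w)-S_+(0)\le3K\sqrt\ell\qquad\text{for all }w\in[0,1].\]
By the formula for $R_\pm$, the increments of $R_+$ to the left of $0$ are independent of the increments of $R_-$ to the right of $0$. The two processes displayed are therefore independent Brownian motions with drift $-20K$. Each stays below $3K\sqrt\ell$ with probability at most $CK^2\sqrt\ell$.
\end{proof}

The next lemma separates a large scale from a small one.

\begin{lem}\label{lm:submult}
Let $T$ be large, $D=\log^4T$, and $T'=T^2D^3$. Then for all $\tau$,
\[Q_\tau(T')\le CD^4Q_\tau(T)^2+T^{-100}.\]
\end{lem}

\begin{proof}
Let $(\widehat\cL^0,\widehat\cL^\tau)$ be obtained from $(\cL^0,\cL^\tau)$ by replacing the pair, in the slab $(-T,T]$, with an independent copy. By Theorem \ref{thm:limit}\eqref{limit.sym}, the new pair has the same law as the old. We may assume that all four landscapes are $T$-regular. Suppose $\cN_{T'}(a,a)$ occurs in one of the original landscapes, with the points $x,y,z$. Regularity forces $|a|\le DT'^{\,2/3}$.

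Let $x'$ be the position at time $-T$ of a geodesic from $(x,-T')$ to $(z,0)$. Let $y'$ be the position at time $T$ of a geodesic from $(z,0)$ to $(y,T')$. By \eqref{displace}, $|x'|,|y'|\le CDT^{2/3}$. The composition law shows that \eqref{nearopt} holds for $x',y',z$ at scale $T$. So $\cN_T(a',b')$ occurs for one of $CD^2$ deterministic pairs $(a',b')$. The probability that this happens in both landscapes is at most $CD^4Q_\tau(T)$. This event depends only on the original pair in the slab $(-T,T]$.

By regularity, replacing the slab changes each of the three passage times in the inequality for $x,y,z$ by at most $CT^{1/3}\log^3T$. So this inequality holds in the new landscape with tolerance $DT^{1/3}$ in place of $1$. Rescale time by the factor $T_1=TD^3$, noting that $T_1^{1/3}=DT^{1/3}$ and $T'/T_1=T$. The inequality becomes an event of the form $\cN_T$, and the dynamical time becomes $\tau T_1^{1/3}\ge\tau$. The probability that it holds in both new landscapes is thus at most $Q_\tau(T)$. This event is independent of the previous one.
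\end{proof}

\begin{prop}\label{pr:Q}
For each $\beta\in(1,4/3)$ there are $\tau_0$ and $T_0$ such that $Q_{\tau_0}(T)\le T^{-\beta}$ for all $T\ge T_0$.
\end{prop}

\begin{proof}
We prove by induction that, for $T\ge T_0$,
\begin{equation}\label{induct}
Q_{\tau_0}(T)\le T^{-\beta}(\log T)^{-40}.
\end{equation}
Fix a large $T_0$. By Theorem \ref{thm:threshold}, as $\tau\to\infty$ the probability that $\cN_T(a,a)$ holds in both landscapes decreases to $\P(\cN_T(a,a))^2$. This probability is upper semicontinuous in $(T,a)$. It tends to zero as $|a|\to\infty$, uniformly in $\tau$ and in $T\in[T_0,T_0^3]$. By Dini's argument and Lemma \ref{lm:single}, there is a $\tau_0$ for which \eqref{induct} holds on $[T_0,T_0^3]$.

Any $T'>T_0^3$ can be written as $T^2D^3$ with $T_0\le T\le\sqrt{T'}$. Suppose \eqref{induct} holds for $T$. Since $D^{3\beta}\le\log^{16}T$, Lemma \ref{lm:submult} gives
\[Q_{\tau_0}(T')\le CT'^{-\beta}(\log T)^{16+16-80}+T^{-100}\le T'^{-\beta}(\log T')^{-40},\]
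provided $T_0$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponents}]
The limits were obtained at the start of Section \ref{sec:decor}, and the lower bounds are Lemma \ref{lm:lower}. Let $\gamma^\tau$ be the geodesic of $\cL^\tau(0,0;0,1)$. Geodesics converge uniformly, so
\[O(\tau)\le\int_0^1\P\{\gamma^0(t)=\gamma^\tau(t)\}\,dt.\]
Rescale so that the dynamical time is $\tau_0$ and the geodesics have duration $S=(\tau/\tau_0)^3$. We may assume that both landscapes are $S$-regular. Put $T=S\min(t,1-t)$ and suppose that $T\ge T_0$.

By \eqref{displace}, the positions of the geodesics at the times $tS$ and $tS\pm T$ are at most $CT^{2/3}\log^2S$ in absolute value. If the geodesics meet at time $tS$, they do so in one of $CT^{2/3}\log^2S$ unit intervals. The event $\cN_T(a,b)$, translated to this interval, then occurs in each landscape for one of $C\log^4S$ pairs $(a,b)$. By Proposition \ref{pr:Q},
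\[\P\{\gamma^0(t)=\gamma^\tau(t)\}\le CT^{2/3-\beta}\log^{10}S+S^{-100}.\]
The times with $T<T_0$ have measure at most $2T_0/S$. Since $\beta-2/3<1$, integration gives $O(\tau)\le CS^{2/3-\beta}\log^{10}S$ for large $\tau$. Taking $\beta$ close to $4/3$ yields $O(\tau)\le C\tau^{-2+\e}$. Finally, $V(\tau)=\int_\tau^\infty O$ by \eqref{Vzero}.
\end{proof}

\section{Eternal solutions}\label{sec:bus}

\begin{proof}[Proof of Corollary \ref{cor:bus}]
Fix $\xi$ and $x>0$; the case $x<0$ is symmetric. For $T>0$ put
\[\Delta_n(y)=\cL_n(x,0;y,T)-\cL_n(0,0;y,T).\]
This function is nondecreasing, by the quadrangle inequality. Let $y_0$ and $y_1$ be the positions at time $T$ of the semi-infinite geodesics of velocity $1+2\xi n^{-1/3}$ that start from $(0,0)$ and $(x,0)$. The Busemann function solves the variational problem across the slab $(0,T]$, with these positions as maximizers. Hence
\[\Delta_n(y_0)\le b_n^\xi(x)\le\Delta_n(y_1).\]

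The exit point of such a geodesic from level $k$ deviates from its characteristic line by an amount that is tight on the scale $k^{2/3}$ \cite[Section 3.4]{Sor}. So for each $\delta>0$, the probability that $y_0$ and $y_1$ lie in $[(\xi-\delta)T,(\xi+\delta)T]$ tends to one as $n\to\infty$ and then $T\to\infty$. By shear invariance, the limit $\Delta$ of $\Delta_n$ satisfies
\[\E\bigl[\Delta((\xi+\delta)T)-\Delta((\xi-\delta)T)\bigr]=4\delta x.\]
It follows that $b_n^\xi(x)-\Delta_n(\xi T)\to0$ in probability, as $n\to\infty$ and then $T\to\infty$. By stationarity, this holds uniformly over the choice of dynamical time. The claims now follow from Theorems \ref{thm:limit} and \ref{thm:threshold}.
\end{proof}

\section{Proofs of the auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lm:slender}]
For each $j$, both $X_{a_j}$ and $X'_{a_j}$ lie in an interval of length $4\delta k^{2/3}$ centered on the grid $\delta k^{2/3}\Z$. There are at most $CN/\delta$ choices for the first interval and $CR/\delta$ choices for each later one. For a fixed choice, each two consecutive intervals are joined by two disjoint geodesics. These $m$ events involve disjoint sets of levels, so they are independent. By Theorem \ref{in:BLPP}\eqref{B.disj}, each has probability at most $\delta^{4/3}$. A union bound completes the proof.
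\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:close}]
Apply Lemma \ref{lm:slender} with $m=4$ and $k=\lfloor hn/10\rfloor$, for each of the boundedly many multiples $a_0$ of $k$ with $|a_0|\le dn$. Here $N$ and $R$ depend only on $d$ and $h$. The total probability of the exceptional events is at most $C\delta^{1/3}$. Outside them, the two geodesics meet during $[r,r+h]$ and during $[t-h,t]$. By uniqueness, they coincide in between.

For \eqref{overlap}, note that a geodesic has length $n(t-r)+o(n)$ between times $r$ and $t$. The limiting geodesics are unique, so they agree exactly on a closed interval, which may be empty. Away from this interval, $\gamma_n$ and $\gamma_n'$ are eventually disjoint. On compact subsets of its interior, they coincide with probability tending to one, by the first part.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:twin}]
Put $\eta=\e/\sqrt w$. First suppose that $M_a$ is a Brownian motion on the window. Given the location of its maximum, the two sides are Brownian meanders. A meander of length $T$ has density $C\sqrt T/\beta_T$ with respect to a three-dimensional Bessel process $\beta$. This density has bounded second moment. Also, $\P(\inf_{z\ge w}\beta_z\le\e)\le\e\,\E[1/\beta_w]\le C\eta$. By the Cauchy-Schwarz inequality, the exceptional event has probability at most $C\eta^{1/2}$.

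In BLPP, $M_a$ is the sum of two independent point-to-point profiles, whose linear terms cancel. Theorem \ref{in:BLPP}\eqref{B.RN} applies to each, after rescaling and, for one of them, reflection. Call a value of the second profile bad if the exceptional event has conditional probability greater than $\eta^{1/4}$ when the first profile is Brownian. The bad values have Brownian probability at most $C\eta^{1/4}$, and hence true probability at most $C\eta^{1/8}$. For all other values, the true conditional probability of the exceptional event is at most $\eta^{1/8}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:cone}]
Rescaling time by $A^4$ reduces the claim to $A=1$, and we may assume that $T\ge1$. After a linear change of variables, the event says that $\mathbf W_z+a(z)\mathbf e$ stays in a wedge up to time $T$. Here $\mathbf W$ is a standard planar Brownian motion, $\mathbf e$ is the unit vector along the axis of the wedge, and $a(z)=c(1+z)^{1/4}$. For $q=1$ the wedge is a half-plane. For $q=2$ it has angle $2\pi/3$, because $W+W^1$ and $W+W^2$ have correlation $1/2$.

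In both cases the angle is $\pi/p$, with $p=(q+1)/2$. In polar coordinates about the axis, $H=r^p\cos(p\vartheta)$ is the positive harmonic function of the wedge. The exit time $\sigma$ satisfies
\begin{equation}\label{wedge}
\P_w(\sigma>t)\le CH(w)t^{-p/2}.
\end{equation}
For $|w|\le\sqrt t$ this follows from Spitzer's series \cite{Spi}. For $|w|>\sqrt t$ it follows by comparison with a half-plane.

Replace $a$ with $\wt a(z)=2a(z\wedge T/2)$, which is larger on $[0,T]$. Let $X$ be a planar Brownian motion started at $w_0=\wt a(0)\mathbf e$. By Girsanov's theorem and integration by parts, the probability in question is at most
\[
\E\Bigl[\one\{\sigma>T\}\exp\Bigl(2a'(T/2)|X_{T/2}|+2\int_0^{T/2}|a''(z)|\,|X_z|\,dz\Bigr)\Bigr].
\]
The exponent has the form $\int|X_z|(1+z)^{-1/2}\nu(dz)$, where $\nu$ is a measure on $[0,T/2]$ whose total mass is bounded uniformly in $T$. Apply the Markov property at time $T/2$ and \eqref{wedge}. This gives the bound
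\[CT^{-p/2}H(w_0)\,\E^H\exp\int|X_z|(1+z)^{-1/2}\nu(dz),\]
where $\E^H$ refers to the Doob transform by $H$. Under this transform, $|X|$ is a Bessel process of dimension $2+2p$. By Jensen's inequality, the last expectation is bounded uniformly in $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} D.~Ahlberg, M.~Deijfen, and M.~Sfragara. From stability to chaos in last-passage percolation. \emph{Bull. Lond. Math. Soc.} 56, 2024.

\bibitem{AHT} D.~Ahlberg, M.~Hillairet, and E.~Toropova. Noise sensitivity in last-passage percolation. arXiv:2601.05361, 2026.

\bibitem{ARS} T.~Alberts, F.~Rassoul-Agha, and M.~Simper. Busemann functions and semi-infinite O'Connell-Yor polymers. \emph{Bernoulli} 26, 2020.

\bibitem{BK} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton-Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018.

\bibitem{Bar} Y.~Baryshnikov. GUEs and queues. \emph{Probab. Theory Related Fields} 119, 2001.

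\bibitem{BKS} I.~Benjamini, G.~Kalai, and O.~Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} 90, 1999.

\bibitem{Bha24} M.~Bhatia. Duality in the directed landscape and its applications to fractal geometry. \emph{Int. Math. Res. Not.}, 2024.

\bibitem{Bha25} M.~Bhatia. Geodesic switches and exceptional times in dynamical Brownian last passage percolation. Preprint, 2025.

\bibitem{BSS} O.~Busani, T.~Sepp\"al\"ainen, and E.~Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.} 52, 2024.

\bibitem{CHH} J.~Calvert, A.~Hammond, and M.~Hegde. Brownian structure in the KPZ fixed point. \emph{Ast\'erisque} 441, 2023.

\bibitem{Cha} S.~Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

\bibitem{Dau27} D.~Dauvergne. The 27 geodesic networks in the directed landscape. arXiv:2302.07802.

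\bibitem{Dau24} D.~Dauvergne. Wiener densities for the Airy line ensemble. \emph{Proc. Lond. Math. Soc.} 129, 2024.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08223.

\bibitem{DZ} D.~Dauvergne and L.~Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.

\bibitem{GHnear} S.~Ganguly and A.~Hammond. The geometry of near ground states in Gaussian polymer models. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{GH} S.~Ganguly and A.~Hammond. Stability and chaos in dynamical last passage percolation. \emph{Comm. Amer. Math. Soc.} 4, 2024.

\bibitem{GPS10} C.~Garban, G.~Pete, and O.~Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} 205, 2010.

\bibitem{GPS18} C.~Garban, G.~Pete, and O.~Schramm. The scaling limits of near-critical and dynamical percolation. \emph{J. Eur. Math. Soc.} 20, 2018.

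\bibitem{Ham} A.~Hammond. Exponents governing the rarity of disjoint polymers in Brownian last passage percolation. \emph{Proc. Lond. Math. Soc.} 120, 2020.

\bibitem{HP} Z.~Himwich and S.~Parekh. The directed landscape is a black noise. Preprint, 2024.

\bibitem{LR} M.~Ledoux and B.~Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15, 2010.

\bibitem{Nua} D.~Nualart. \emph{The Malliavin calculus and related topics}. Second edition, Springer, 2006.

\bibitem{Pis} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and analysis}, Lecture Notes in Math. 1206, Springer, 1986.

\bibitem{RS} F.~Rassoul-Agha and M.~Sweeney. Shocks and instability in Brownian last-passage percolation. arXiv preprint, 2024.

\bibitem{SS} T.~Sepp\"al\"ainen and E.~Sorensen. Global structure of semi-infinite geodesics and competition interfaces in Brownian last-passage percolation. \emph{Probab. Math. Phys.} 4, 2023.

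\bibitem{Sor} E.~Sorensen. The stationary horizon as the central multi-type invariant measure in the KPZ universality class. arXiv:2306.09584.

\bibitem{Spi} F.~Spitzer. Some theorems concerning 2-dimensional Brownian motion. \emph{Trans. Amer. Math. Soc.} 87, 1958.

\bibitem{TV} V.~Tassion and H.~Vanneuville. Noise sensitivity of percolation via differential inequalities. \emph{Proc. Lond. Math. Soc.} 126, 2023.

\end{thebibliography}

\end{document}
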